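\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Approximation of Volume Preserving Maps]{Smooth Approximation and Lusin Approximation of Volume Preserving Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every integer $k\geq 1$, each volume preserving $C^{k}$ diffeomorphism of a closed manifold is a $C^{k}$ limit of smooth volume preserving diffeomorphisms. The case $k=1$ is a theorem of Avila. We also prove that an injective volume preserving or symplectic map in a suitable Sobolev class coincides, off a set of small measure, with a $C^{k}$ diffeomorphism of the same kind. In the opposite direction, we give a measure preserving map whose approximate derivative is the identity but which has no such approximation.
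\end{abstract}
\maketitle

\section{Introduction}

A map $f$ between open subsets of $\R^{n}$ preserves the volume form if $\det Df=1$. This equation defines the maps of conservative dynamics and the deformations of incompressible materials. It is nonlinear, so it is destroyed both by convolution and by partitions of unity.

Without such a constraint there are two classical ways to improve the regularity of a map. A $C^{k}$ map is a limit of smooth maps in the $C^{k}$ topology. A Sobolev map of order $k$ has a Lusin approximation, meaning that it agrees with a $C^{k}$ map off a set of small measure (Theorem \ref{classicallusin}). This article asks whether these approximations can be made to preserve volume.

The first question is the regularization problem for conservative maps. Zehnder \cite{Zeh77} solved its symplectic analogue, and also treated volume preserving maps whose derivatives of order $k$ are H\"older continuous. The natural strategy is to mollify and then solve a prescribed Jacobian equation. That equation gains a derivative in H\"older spaces \cite{DM90}, but a continuous density need not be the Jacobian of any $C^{1}$ diffeomorphism \cite{BK98, McM98}. Avila \cite{Avi10} overcame this difficulty for $k=1$. For integers $k\geq 2$ the problem is recorded as open by Teixeira \cite{Tei20}, who asks whether one can at least gain H\"older regularity of the $k$th derivative near one point by a local, $C^{1}$ small perturbation.

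We solve the regularization problem for every $k$ (Theorem \ref{smoothapprox}). The construction is local, so it also answers Teixeira's question (Proposition \ref{local}). It works for compact families of maps too. As a result, the group of volume preserving $C^{k}$ diffeomorphisms has the weak homotopy type of the group of all orientation preserving diffeomorphisms, as Moser's theorem \cite{Mos65} gives for $k=\infty$.

For the second question, Whitney \cite{Whi51} showed that a measurable map has $C^{1}$ Lusin approximations exactly when it is approximately differentiable almost everywhere. Lusin type theorems are also known for measure preserving homeomorphisms \cite{AE79}, where no derivatives are involved, and for diffeomorphisms with prescribed derivative \cite{GGH25}, where the Jacobian is free on the exceptional set. We show that injective Sobolev maps preserving the volume form or the symplectic form have Lusin approximations by $C^{k}$ diffeomorphisms which preserve that form everywhere (Theorem \ref{lusin}). This applies, with $k=1$, to all injective Lipschitz maps of either kind. On the other hand, approximate differentiability with unit Jacobian is not sufficient (Theorem \ref{nolusin}), so Whitney's theorem has no direct conservative analogue.

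Both positive results come from one estimate. We mollify $f$ at a variable scale $r$, using an operator on differential forms in the manner of de Rham \cite{dR84}. The resulting error in the volume form is a sum of commutators. It has an explicit primitive of size $o(r^{k})$, which is one order better than the error itself (Lemma \ref{defect}). Moser's flow \cite{Mos65} for this primitive is of class $C^{k}$, so no elliptic estimate is needed. Commutators of a mollifier with a product are familiar from \cite{CET94, CDS12}. For curves subject to a signed area constraint, the scheme of passing to a compact set of uniform Lebesgue points and correcting a higher order area error in the gaps appears in \cite{Spe16}.

The map in Theorem \ref{nolusin} closes up a dense family of thin slabs. A volume preserving approximation would have to carry the volume of these slabs away through the set where the two maps differ. We show that this makes the Marcinkiewicz integral of the coincidence set infinite, which forces that set to be null.

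We end the introduction with notation and the classical result we need. Throughout, $n\geq 2$ and $k\geq 1$ are integers and smooth means $C^{\infty}$.

\begin{definition}\label{form}
The letter $\sigma$ denotes one of the following $q$-forms on $\R^{n}$:
\begin{itemize}
\item The volume form $dx_{1}\wedge \dots \wedge dx_{n}$, with $q=n$.
\item For even $n$, the symplectic form $\sum_{i=1}^{n/2} dx_{2i-1}\wedge dx_{2i}$, with $q=2$.
\end{itemize}
A Sobolev map $f$ preserves $\sigma$ if $f^{*}\sigma=\sigma$ almost everywhere.
\end{definition}

In both cases $X\mapsto \iota_{X}\sigma$ is an isomorphism from vectors to $(q-1)$-covectors. Fix $\tau>0$ so that the same is true of every $q$-covector $\sigma'$ with $|\sigma'-\sigma|\leq \tau$. A diffeomorphism of $\R^{n}$ has compact support if it is the identity outside a compact set. The following theorem can be found in \cite{CZ61, Zie89}.

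\begin{theorem}\label{classicallusin}
Let $\Omega\subset \R^{n}$ be bounded and open, $1\leq p<\infty$ and $f\in W^{k,p}_{\mathrm{loc}}(\Omega,\R^{n})$. For every $\varepsilon>0$ there is $g\in C^{k}(\R^{n},\R^{n})$ with
\[\mathcal{L}^{n}(\{x\in \Omega: g(x)\neq f(x)\})<\varepsilon.\]
\end{theorem}

\begin{remark}
The integrability assumed in Theorem \ref{lusin} is what makes $|Df|^{q}$ locally integrable. We do not claim that it is optimal. The theorem gives no control of the approximation on the exceptional set. In particular, it does not decide whether bi-Lipschitz symplectic maps are uniform limits of smooth ones.
\end{remark}

\section{Smooth Approximation of Volume Preserving Diffeomorphisms}

Let $M$ be a closed connected smooth manifold of dimension $n$ with a smooth volume form $\mu$. We write $\Diff^{k}_{+}(M)$ for the group of orientation preserving $C^{k}$ diffeomorphisms and $\Diff^{k}_{\mu}(M)$ for the subgroup preserving $\mu$. Both carry the $C^{k}$ topology, and we use the same notation with $\infty$ in place of $k$.

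\begin{theorem}\label{smoothapprox}
For every integer $k\geq 1$, the group $\Diff^{\infty}_{\mu}(M)$ is dense in $\Diff^{k}_{\mu}(M)$. Moreover, the inclusions
\[\Diff^{\infty}_{\mu}(M)\longrightarrow \Diff^{k}_{\mu}(M)\longrightarrow \Diff^{k}_{+}(M)\]
are weak homotopy equivalences.
\end{theorem}

We begin with four lemmas in $\R^{n}$. They are stated for both choices of $\sigma$, and for Sobolev maps, because we use them again in Section \ref{sectionlusin}.

\begin{definition}\label{scale}
Let $U\subset \Omega\subset \R^{n}$ be open and $A\geq 1$. A scale function is a smooth function $r\colon U\to (0,1]$ such that the closed ball $B_{x}=\overline{B}(x,r(x))$ lies in $\Omega$ for each $x\in U$, and
\[|D^{m}r|\leq Ar^{1-m}\qquad \mbox{for }1\leq m\leq k+2.\]
\end{definition}

In the lemmas, $C$ denotes a constant depending only on $n$, $k$ and $A$. Once a point $x\in U$ is fixed, we write $r=r(x)$ in estimates and use the averaged norms
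\[\|\alpha\|_{s}=\left(\frac{1}{\mathcal{L}^{n}(B_{x})}\int_{B_{x}}|\alpha|^{s}\right)^{1/s}.\]

Fix $\varphi\in C^{\infty}_{c}(B(0,1))$ such that $\int P\varphi=P(0)$ for every polynomial $P$ of degree at most $nk$. One can take $\varphi$ to be a nonnegative bump function $b$ times a polynomial, since $(P,Q)\mapsto \int PQb$ is an inner product on these polynomials. Put $T_{y}(x)=x+r(x)y$. For a differential form $\alpha$ on $\Omega$ with locally integrable coefficients, define a form on $U$ by
\begin{equation}\label{operator}
R\alpha=\int \varphi(y)\, T_{y}^{*}\alpha \dd y.
\end{equation}
We apply $R$ to maps componentwise.

\begin{lemma}\label{mollifier}
The form $R\alpha$ is smooth on $U$ and the following hold:
\begin{enumerate}
\item $|D^{m}R\alpha(x)|\leq Cr^{-m}\|\alpha\|_{1}$ for $x\in U$ and $0\leq m\leq k+1$.
\item If the distribution $d\alpha$ is locally integrable, then $dR\alpha=Rd\alpha$.
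\item If the coefficients of $\alpha$ are polynomials of degree less than $nk$, then $R\alpha=\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\alpha=a\,dx_{I}$. Since $dr\wedge dr=0$,
\begin{equation}\label{pullback}
T_{y}^{*}\alpha=a(x+ry)\Big(dx_{I}+\sum_{i\in I}\pm\, y_{i}\,dr\wedge dx_{I\setminus \{i\}}\Big).
\end{equation}
Thus each coefficient of $R\alpha$ is a sum of terms
\begin{equation}\label{kernel}
c(x)\int r(x)^{-n}\,\widetilde{\varphi}\left(\frac{z-x}{r(x)}\right)a(z)\dd z,
\end{equation}
where $c$ is $1$ or $\pm\partial_{j}r$, and $\widetilde{\varphi}(y)$ is $\varphi(y)$ or $y_{i}\varphi(y)$. These terms are smooth in $x$. By Definition \ref{scale}, $|D^{m}c|\leq Cr^{-m}$ for $m\leq k+1$. The derivatives of order $m$ in $x$ of the kernel are bounded by $Cr^{-n-m}$ and vanish for $z\notin B_{x}$. This gives (1).

Statement (2) holds for smooth $\alpha$ because $d$ commutes with pullback. The general case follows from (1) by approximating $\alpha$ and $d\alpha$ in $L^{1}_{\mathrm{loc}}$.

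Under the hypothesis of (3), the expression \eqref{pullback} is a polynomial in $y$ of degree at most $nk$. Its integral against $\varphi$ is therefore its value at $y=0$, which is $\alpha$.
\end{proof}

The next lemma is the main estimate. For $f\in W^{1,q}_{\mathrm{loc}}(\Omega,\R^{n})$, a point $x\in U$ and a polynomial map $P$ of degree at most $k$, set
\begin{equation}\label{excess}
e(x,P)=r^{-k}\|f-P\|_{q}+r^{1-k}\|Df-DP\|_{q}.
\end{equation}

\begin{lemma}\label{defect}
Suppose $f\in W^{1,q}_{\mathrm{loc}}(\Omega,\R^{n})$ preserves $\sigma$. Then there is a smooth $(q-1)$-form $\theta$ on $U$ such that
\[(Rf)^{*}\sigma=\sigma+d\theta\]
and the following holds. Let $x\in U$ and let $P$ be a polynomial map of degree at most $k$ with $|DP|\leq A$ on $B_{x}$ and $e=e(x,P)\leq 1$. Then
\begin{equation}\label{mainestimate}
|D^{m}(Rf-P)(x)|+|D^{m}\theta(x)|\leq Ce\,r^{k-m}\qquad \mbox{for }0\leq m\leq k+1.
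\end{equation}
\end{lemma}

\begin{proof}
Since $Rf-P=R(f-P)$, the first term of \eqref{mainestimate} is bounded by Lemma \ref{mollifier}(1).

For a function $u$ and a form $\beta$ define the commutator
\[[u,\beta]=R(u\beta)-(Ru)(R\beta).\]
It is bilinear and vanishes when $u$ is constant. Let $q'=q/(q-1)$. Lemma \ref{mollifier}(1), the Leibniz rule and H\"older's inequality give
\begin{equation}\label{commutator}
|D^{m}[u,\beta](x)|\leq Cr^{-m}\|u\|_{q}\|\beta\|_{q'}\qquad \mbox{for }0\leq m\leq k+1.
\end{equation}

Consider one monomial $dx_{i_{1}}\wedge \dots \wedge dx_{i_{q}}$ of $\sigma$. Write $u_{j}=f_{i_{j}}$ and, for $1\leq j\leq q$,
\[\lambda_{j}=dRu_{1}\wedge \dots \wedge dRu_{j-1},\qquad \beta_{j}=du_{j}\wedge \dots \wedge du_{q},\]
with $\lambda_{1}=1$. Approximating $f$ by smooth maps in $W^{1,q}_{\mathrm{loc}}$ shows that $d\beta_{j+1}=0$ and $d(u_{j}\beta_{j+1})=\beta_{j}$ as distributions, for $j<q$. By Lemma \ref{mollifier}(2),
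\[d[u_{j},\beta_{j+1}]=R\beta_{j}-dRu_{j}\wedge R\beta_{j+1}.\]
Each $\lambda_{j}$ is closed and has degree $j-1$. Hence the exterior derivative of
\begin{equation}\label{primitive}
\sum_{j=1}^{q-1}(-1)^{j}\lambda_{j}\wedge [u_{j},\beta_{j+1}]
\end{equation}
is the telescoping sum
\[\sum_{j=1}^{q-1}(\lambda_{j+1}\wedge R\beta_{j+1}-\lambda_{j}\wedge R\beta_{j})=dRu_{1}\wedge \dots \wedge dRu_{q}-R\beta_{1}.\]
Let $\theta$ be the sum of the forms \eqref{primitive} over the monomials of $\sigma$. Then
\[d\theta=(Rf)^{*}\sigma-R(f^{*}\sigma)=(Rf)^{*}\sigma-R\sigma=(Rf)^{*}\sigma-\sigma.\]

It remains to estimate \eqref{primitive} at $x$. We have $\|Df\|_{q}\leq A+1$ and $dRu_{i}=Rdu_{i}$. So Lemma \ref{mollifier}(1) gives
\begin{equation}\label{lambda}
|D^{m}\lambda_{j}(x)|\leq Cr^{-m}\qquad \mbox{for }0\leq m\leq k+1.
\end{equation}
Fix $j<q$, write $p_{l}=P_{i_{l}}$ and let $Q=dp_{j+1}\wedge \dots \wedge dp_{q}$. The coefficients of $p_{j}Q$ have degree at most $k+(q-1)(k-1)<nk$. Thus $[p_{j},Q]=0$ by Lemma \ref{mollifier}(3), and
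\[[u_{j},\beta_{j+1}]=[u_{j}-p_{j},\beta_{j+1}]+[p_{j}-p_{j}(x),\beta_{j+1}-Q].\]
The forms $\beta_{j+1}$ and $Q$ are products of at most $q-1$ factors. Changing one factor at a time and using H\"older's inequality, we obtain
\[\|\beta_{j+1}\|_{q'}\leq C,\qquad \|\beta_{j+1}-Q\|_{q'}\leq Ce\,r^{k-1}.\]
Also $\|u_{j}-p_{j}\|_{q}\leq e\,r^{k}$ and $\|p_{j}-p_{j}(x)\|_{q}\leq Ar$. Now \eqref{commutator} yields
\[|D^{m}[u_{j},\beta_{j+1}](x)|\leq Ce\,r^{k-m}\qquad \mbox{for }0\leq m\leq k+1.\]
Together with \eqref{lambda} and the Leibniz rule, this proves \eqref{mainestimate}.
\end{proof}

Estimates of this type let us cross the boundary of $U$.

\begin{lemma}\label{zeroextension}
Let $U\subsetneq \R^{n}$ be open and $\rho(x)=\dist(x,\R^{n}\setminus U)$. Suppose $w\in C^{k}(U)$ and $|D^{m}w|=o(\rho^{k-m})$ as $\rho\to 0$, for $0\leq m\leq k$. Then the extension of $w$ by zero is $C^{k}$, and its derivatives of order at most $k$ vanish outside $U$.
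\end{lemma}

\begin{proof}
Extend each $D^{m}w$ by zero and let $a\notin U$. Since $\rho(x)\leq |x-a|$, these extensions are continuous at $a$. For $m<k$ they are $o(|x-a|)$, so they are differentiable at $a$ with derivative zero.
\end{proof}

The error $d\theta$ is removed by Moser's method \cite{Mos65}.

\begin{lemma}\label{moser}
Let $\theta$ be a smooth $(q-1)$-form on an open set $U\subset \R^{n}$ with $|d\theta|\leq \tau$. For $t\in [0,1]$ define a vector field $X_{t}$ by
\[\iota_{X_{t}}(\sigma+t\,d\theta)=-\theta \mbox{ on }U,\qquad X_{t}=0\mbox{ on }\R^{n}\setminus U.\]
\begin{enumerate}
\item If $\theta$ satisfies the bounds \eqref{mainestimate} at $x$, with $e,r\leq 1$, then $|D^{m}X_{t}(x)|\leq Ce\,r^{k-m}$ for $0\leq m\leq k$.
\item Suppose the fields $X_{t}$ are supported in a fixed compact set, that $D^{m}X_{t}(x)$ is continuous on $[0,1]\times \R^{n}$ for $m\leq k$, and that $DX_{t}=0$ outside $U$. Then the time one map $\psi$ of $X_{t}$ is a $C^{k}$ diffeomorphism of $\R^{n}$ with $\psi(x)=x$ and $D\psi(x)=I$ for $x\notin U$. On $U$ it is smooth and satisfies $\psi^{*}(\sigma+d\theta)=\sigma$.
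\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma_{t}=\sigma+t\,d\theta$. Then $X_{t}=L(\sigma_{t})\theta$, where $L$ is a matrix valued function which is smooth near the compact set $\{\sigma':|\sigma'-\sigma|\leq \tau\}$. In the situation of (1) we have
\[|D^{m}d\theta(x)|\leq Ce\,r^{k-1-m}\leq Cr^{-m}\qquad \mbox{for }0\leq m\leq k.\]
The chain rule gives $|D^{m}(L(\sigma_{t}))(x)|\leq Cr^{-m}$ for $m\leq k$, and (1) follows from the Leibniz rule.

In the situation of (2), the flow $\psi_{t}$ consists of $C^{k}$ diffeomorphisms. Since $X_{t}$ and $DX_{t}$ vanish outside $U$, we have $\psi_{t}(x)=x$ and $D\psi_{t}(x)=I$ there. So $\psi_{t}$ preserves $U$, where $X_{t}$ is smooth. On $U$, Cartan's formula gives
\[\frac{d}{dt}\psi_{t}^{*}\sigma_{t}=\psi_{t}^{*}(d\iota_{X_{t}}\sigma_{t}+d\theta)=0.\qedhere\]
\end{proof}

For the rest of this section $\sigma$ is the volume form. Let $\Lambda$ be a compact metric space. A $C^{k}$ family is a map $(\lambda,x)\mapsto f_{\lambda}(x)$ on $\Lambda\times \Omega$ whose derivatives in $x$ of order at most $k$ exist and are jointly continuous. We call the family smooth on an open subset of $\Lambda\times \Omega$ if this holds there for derivatives in $x$ of every order. The same terms apply on $\Lambda\times M$. For the density statement in Theorem \ref{smoothapprox} it is enough to take $\Lambda$ to be a point.

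\begin{proposition}\label{local}
Let $f_{\lambda}\colon \Omega\to \R^{n}$ be a $C^{k}$ family with $\det Df_{\lambda}=1$. Let $\eta_{\lambda}\geq 0$ be a smooth family of functions with compact support in $\Lambda\times \Omega$. Then there are $\varepsilon_{0}>0$ and a $C^{k}$ family $F_{\varepsilon,\lambda}\colon \Omega\to \R^{n}$, parameterized by $[0,\varepsilon_{0}]\times \Lambda$, such that:
\begin{enumerate}
\item $\det DF_{\varepsilon,\lambda}=1$, and $F_{\varepsilon,\lambda}(x)=f_{\lambda}(x)$ whenever $\varepsilon\eta_{\lambda}(x)=0$.
\item The family $F$ is smooth on the set where $\varepsilon\eta_{\lambda}(x)>0$.
\item Suppose $\Lambda'\subset \Lambda$ is closed and the restriction of $f$ to $\Lambda'\times \Omega$ is smooth near a compact set $Z\subset \Lambda'\times \Omega$. Then, after decreasing $\varepsilon_{0}$, the restriction of $F$ to $[0,\varepsilon_{0}]\times \Lambda'\times \Omega$ is smooth near $[0,\varepsilon_{0}]\times Z$.
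\end{enumerate}
\end{proposition}

\begin{proof}
For fixed $\varepsilon$ and $\lambda$ put $r=\varepsilon\eta_{\lambda}$ and $U=\{r>0\}$. If $\varepsilon_{0}$ is small, then $|D^{m}r|\leq 1$ for $0\leq m\leq k+2$ and all the balls $B_{x}$ lie in a fixed compact subset of $\Omega$. So $r$ is a scale function on $U$, and $r(x)\leq \dist(x,\R^{n}\setminus U)$. Let $\omega$ be a nondecreasing modulus of continuity for all the maps $D^{k}f_{\lambda}$ on this compact set.

For $x\in U$ let $P_{x}$ be the Taylor polynomial of $f_{\lambda}$ of degree $k$ at $x$. Taylor's theorem gives $e(x,P_{x})\leq C\omega(r)$. Also $|DP_{x}|\leq A$ on $B_{x}$, for some $A$ independent of $\varepsilon$, $\lambda$ and $x$. Let $\theta$ be the form given by Lemma \ref{defect} for $f_{\lambda}$. Decreasing $\varepsilon_{0}$, we have $e(x,P_{x})\leq 1$ and then $|d\theta|\leq \tau$ on $U$, so the fields $X_{t}$ of Lemma \ref{moser} are defined. Since $D^{m}P_{x}(x)=D^{m}f_{\lambda}(x)$ for $m\leq k$, Lemma \ref{defect} and Lemma \ref{moser}(1) give
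\begin{equation}\label{localestimate}
|D^{m}(Rf_{\lambda}-f_{\lambda})|+|D^{m}X_{t}|\leq C\omega(r)\,r^{k-m}\quad \mbox{on }U,\qquad 0\leq m\leq k.
\end{equation}

Define $G=Rf_{\lambda}$ on $U$ and $G=f_{\lambda}$ on $\Omega\setminus U$. By Lemma \ref{zeroextension}, $G-f_{\lambda}$ and $X_{t}$ are $C^{k}$ and vanish to order $k$ outside $U$. Their derivatives of order at most $k$ are jointly continuous in $(\varepsilon,\lambda,t,x)$. Indeed, where $r>0$ this follows from \eqref{kernel}, even for derivatives of every order, and where $r=0$ it follows from \eqref{localestimate}.

Let $\psi$ be the map in Lemma \ref{moser}(2) and set $F_{\varepsilon,\lambda}=G\circ \psi$. This is a $C^{k}$ family, by continuous dependence of flows on parameters. On $U$ we have
\[F_{\varepsilon,\lambda}^{*}\sigma=\psi^{*}(\sigma+d\theta)=\sigma.\]
Outside $U$ the maps $F_{\varepsilon,\lambda}$ and $f_{\lambda}$ have the same value and derivative. This proves (1). Trajectories starting in $U$ remain in $U$, which gives (2).

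For (3), observe that $dr=0$ wherever $r=0$, because $r\geq 0$. Hence \eqref{operator} makes sense on all of $\Omega$ for continuous $\alpha$, and gives $R\alpha=\alpha$ outside $U$. The commutators in \eqref{primitive} then vanish outside $U$. So the formulas \eqref{operator} and \eqref{primitive} describe $G$, and the extension of $\theta$ by zero, throughout $\Omega$.

Choose a neighbourhood $O$ of $Z$ in $\Lambda'\times \Omega$ whose closure is a compact subset of the set where the restricted family is smooth. For small $\varepsilon_{0}$, differentiating under the integral in \eqref{operator} shows that $G$ and $\theta$ are smooth families on $[0,\varepsilon_{0}]\times O$. The same is then true of $X_{t}$. By \eqref{localestimate}, trajectories starting near $Z$ stay in $O$ if $\varepsilon_{0}$ is small. This proves (3).
\end{proof}

We now prove Theorem \ref{smoothapprox}. Every point of $M$ has a chart in which $\mu$ is the standard volume form. To find one, start from any oriented chart and replace the first coordinate by the integral of the density of $\mu$ in that coordinate. We use only such charts.

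Let $\lambda\mapsto f_{\lambda}$ be a continuous map from $\Lambda$ to $\Diff^{k}_{\mu}(M)$. Cover $\Lambda\times M$ by compact sets $Z_{1},\ldots,Z_{N}$ with $Z_{i}\subset \Lambda_{i}\times \Omega_{i}$. Here $\Lambda_{i}$ is open in $\Lambda$, the set $\Omega_{i}$ is a chart domain, and a single chart domain contains $f_{\lambda}(\overline{\Omega_{i}})$ for all $\lambda\in \overline{\Lambda_{i}}$. Choose smooth families $\eta^{i}\geq 0$ which are positive on $Z_{i}$ and have compact support in $\Lambda_{i}\times \Omega_{i}$.

Apply Proposition \ref{local} with $\eta^{1},\ldots,\eta^{N}$ in turn, leaving the family unchanged outside the support of $\eta^{i}$ at step $i$. At each step take $\varepsilon>0$ so small that the maps remain diffeomorphisms and the conditions on the charts persist. By (2) and (3), we may also arrange that after step $i$ the family is smooth near $Z_{1}\cup \dots \cup Z_{i}$. After step $N$ we have a continuous map $\Lambda\to \Diff^{\infty}_{\mu}(M)$, as close as we wish to the original map in the $C^{k}$ topology. Taking $\Lambda$ to be a point proves the density statement.

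Letting each $\varepsilon$ increase from $0$ gives a homotopy in $\Diff^{k}_{\mu}(M)$ from the original family to the smooth one. Suppose $\Lambda$ is a closed ball and the original family restricts to a continuous map $\partial\Lambda\to \Diff^{\infty}_{\mu}(M)$. Apply (3) at step $i$ also with $\Lambda'=\partial \Lambda\cap \overline{\Lambda_{i}}$, taking for $Z$ the part of the support of $\eta^{i}$ over $\Lambda'$. Then the homotopy restricts over $\partial\Lambda$ to a continuous homotopy in $\Diff^{\infty}_{\mu}(M)$. This is the usual criterion for $\Diff^{\infty}_{\mu}(M)\to \Diff^{k}_{\mu}(M)$ to be a weak homotopy equivalence.

Finally, $\Diff^{\infty}_{\mu}(M)\to \Diff^{\infty}_{+}(M)$ is a homotopy equivalence \cite{EM70, Mos65}, and $\Diff^{\infty}_{+}(M)\to \Diff^{k}_{+}(M)$ is a weak homotopy equivalence by ordinary smoothing. So the composition of the two inclusions in Theorem \ref{smoothapprox} is a weak homotopy equivalence. Hence so is the second inclusion, and the theorem is proved.

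\section{Lusin Approximation of Volume Preserving and Symplectic Maps}\label{sectionlusin}

In this section $\sigma$ is either of the forms in Definition \ref{form}.

\begin{theorem}\label{lusin}
Let $\Omega\subset \R^{n}$ be bounded and open, and let $1\leq p<\infty$ satisfy
\begin{equation}\label{exponent}
\frac{1}{p}\leq \frac{1}{q}+\frac{k-1}{n}.
\end{equation}
Suppose $f\in W^{k,p}_{\mathrm{loc}}(\Omega,\R^{n})$ preserves $\sigma$ and is injective outside a null set. Then for every $\varepsilon>0$ there is a compactly supported $C^{k}$ diffeomorphism $F$ of $\R^{n}$ such that $F^{*}\sigma=\sigma$ everywhere and
\[\mathcal{L}^{n}(\{x\in \Omega: F(x)\neq f(x)\})<\varepsilon.\]
\end{theorem}

For the volume form, \eqref{exponent} reads $kp\geq n$. For the symplectic form and $k=1$ it reads $p\geq 2$. We first treat maps which are affine on finitely many convex sets. This is a standard construction; rearrangements of this kind are used in \cite{Kat73}.

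\begin{lemma}\label{affine}
Let $C_{1},\ldots,C_{N}\subset \R^{n}$ be disjoint nonempty compact convex sets. Let $L_{1},\ldots,L_{N}$ be affine maps preserving $\sigma$ such that the sets $L_{i}(C_{i})$ are disjoint. Then there is a smooth compactly supported diffeomorphism $\Phi$ of $\R^{n}$ which preserves $\sigma$ and equals $L_{i}$ on $C_{i}$ for each $i$.
\end{lemma}

\begin{proof}
Choose $c_{i}\in C_{i}$. For $s\geq 0$, convexity gives $C_{i}+sc_{i}\subset (1+s)C_{i}$, so the sets $C_{i}+sc_{i}$ are disjoint. The same holds for the sets $L_{i}(C_{i})+sL_{i}(c_{i})$.

The special linear and symplectic groups are connected, so there are smooth paths $M_{i}(t)$ of linear maps preserving $\sigma$ from $I$ to $DL_{i}$. Since $n\geq 2$, there are smooth paths $z_{i}(t)$ from $c_{i}$ to $L_{i}(c_{i})$ such that $z_{1}(t),\ldots,z_{N}(t)$ are distinct for each $t$. For a sufficiently large $s$, the maps
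\[x\mapsto M_{i}(t)(x-c_{i})+(1+s)z_{i}(t)\]
send the sets $C_{i}$ to disjoint sets for every $t$. They join $x\mapsto x+sc_{i}$ to $x\mapsto L_{i}(x)+sL_{i}(c_{i})$. Concatenating with the translations above and reparameterizing, we get smooth paths $L_{i}^{t}$ of affine maps preserving $\sigma$, from $\id$ to $L_{i}$, with the sets $L_{i}^{t}(C_{i})$ disjoint for each $t$.

Let $Y_{i}^{t}$ be the vector field generating $L_{i}^{t}$. The form $\iota_{Y_{i}^{t}}\sigma$ is closed on $\R^{n}$, so it equals $dH_{i}^{t}$ for a $(q-2)$-form $H_{i}^{t}$ which is smooth in $(t,x)$. Choose smooth cutoff functions $\chi_{i}^{t}$, with disjoint compact supports, equal to $1$ near $L_{i}^{t}(C_{i})$. Define $Y^{t}$ by $\iota_{Y^{t}}\sigma=d(\sum_{i}\chi_{i}^{t}H_{i}^{t})$. Its time one map is the required $\Phi$.
\end{proof}

Fix $f$ and $\varepsilon$ as in Theorem \ref{lusin}. By Theorem \ref{classicallusin}, there is $g\in C^{k}(\R^{n},\R^{n})$ such that $E=\{x\in \Omega: f(x)=g(x)\}$ satisfies $\mathcal{L}^{n}(\Omega\setminus E)<\varepsilon$. Put $w=f-g$. Then $D^{m}w=0$ almost everywhere on $E$, for $0\leq m\leq k$.

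Almost every $a\in E$ is a density point of $E$ at which the averages of $|D^{k}w|^{p}$ over $B(a,s)$ tend to $0$ as $s\to 0$. For small $s$, each $D^{m}w$ then vanishes on at least half of $B(a,s)$. Condition \eqref{exponent} gives the embedding $W^{k,p}\subset W^{1,q}$ on balls. This embedding and the Poincar\'e inequality for functions vanishing on half of a ball yield
\begin{equation}\label{lebesgue}
s^{-k}\|w\|_{q}+s^{1-k}\|Dw\|_{q}\leq C\|D^{k}w\|_{p}\to 0\qquad \mbox{as }s\to 0,
\end{equation}
where the norms are averages over $B(a,s)$. From now on, constants may depend on $p$ and $g$. By Egorov's theorem, we find a compact set $K_{0}\subset E$ with $\mathcal{L}^{n}(\Omega\setminus K_{0})<\varepsilon$ such that:
\begin{itemize}
\item The map $g$ is injective on $K_{0}$.
\item $g^{*}\sigma=\sigma$ at every point of $K_{0}$.
\item The left hand side of \eqref{lebesgue} tends to $0$ uniformly for $a\in K_{0}$.
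\end{itemize}

Next we give up a little more measure to replace $g$ by a global diffeomorphism. By a box we mean a product of bounded open intervals.

\begin{lemma}\label{globalize}
There are a compact set $K\subset K_{0}$ with $\mathcal{L}^{n}(\Omega\setminus K)<\varepsilon$ and a compactly supported $C^{k}$ diffeomorphism $h$ of $\R^{n}$ such that:
\begin{enumerate}
\item $h=g$ near $K$, and $|h^{*}\sigma-\sigma|\leq \tau/2$ everywhere.
\item Every neighbourhood of $K$ contains a neighbourhood of $K$ which is a finite disjoint union of boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
On the compact set $K_{0}$ the map $g$ is injective and $Dg$ is invertible. So there is $c>0$ with $|g(x)-g(y)|\geq c|x-y|$ for all $x,y$ in a neighbourhood of $K_{0}$.

Consider the closed cubes $Q$ of a grid of side $\ell\leq 1$ which meet $K_{0}$. Let $Q'$ and $Q''$ be the concentric closed cubes of sides $(1-\kappa)\ell$ and $(1-2\kappa)\ell$. Fix $\kappa>0$, independent of $\ell$, so small that the part of $K_{0}$ in the interiors of the cubes $Q''$ omits from $\Omega$ a set of measure less than $\varepsilon$.

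For each $Q$ let $L_{Q}$ be the first order Taylor polynomial of $g$ at a point of $Q\cap K_{0}$. It preserves $\sigma$. Put $v_{Q}=L_{Q}^{-1}\circ g-\id$. As $\ell\to 0$ we have, uniformly in $Q$,
\[|g-L_{Q}|=o(\ell),\qquad |v_{Q}|=o(\ell),\qquad |Dv_{Q}|=o(1)\qquad \mbox{on }Q.\]
The sets $g(Q')$ are at mutual distance at least $c\kappa\ell$ for small $\ell$. Hence the sets $L_{Q}(Q')$ are disjoint for small $\ell$. Lemma \ref{affine} provides $\Phi$ preserving $\sigma$ with $\Phi=L_{Q}$ on each $Q'$.

Choose smooth functions $0\leq \chi_{Q}\leq 1$, supported in the interior of $Q'$ and equal to $1$ on $Q''$, with $|D\chi_{Q}|\leq C/(\kappa\ell)$. The map $h_{0}=\id+\sum_{Q}\chi_{Q}v_{Q}$ satisfies $|Dh_{0}-I|=o(1)$. For small $\ell$ it is therefore a diffeomorphism with $|h_{0}^{*}\sigma-\sigma|\leq \tau/2$, and it maps each $Q'$ onto itself. Let $h=\Phi\circ h_{0}$. Then $h^{*}\sigma=h_{0}^{*}\sigma$, and $h=g$ on each $Q''$.

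Finally choose a dense open set $J\subset \R$ of very small measure. Let $K$ be a compact subset of $K_{0}\cap (\R\setminus J)^{n}$, contained in the interiors of the cubes $Q''$, with $\mathcal{L}^{n}(\Omega\setminus K)<\varepsilon$. Cutting each coordinate axis along a fine partition by points of $J$ gives (2).
\end{proof}

We may assume $K$ is nonempty, since otherwise $F=\id$ will do. Let $U=\R^{n}\setminus K$ and $\rho(x)=\dist(x,K)$. We now fill in $U$ by mollifying $f$ at a scale comparable to $\rho$.

\begin{proposition}\label{fill}
There are a compactly supported $C^{k}$ diffeomorphism $G$ of $\R^{n}$ and a smooth $(q-1)$-form $\Theta$ on $U$, vanishing outside a bounded set, such that:
\begin{enumerate}
\item $G$ is smooth on $U$, while $G=g$ and $DG=Dg$ on $K$.
\item $G^{*}\sigma=\sigma+d\Theta$ and $|d\Theta|\leq \tau$ on $U$.
\item $|D^{m}\Theta|=o(\rho^{k-m})$ as $\rho\to 0$, for $0\leq m\leq k+1$.
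\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Chapter VI, Theorem 2]{Ste70}, there is a smooth function $r$ on $U$ with $c\rho\leq r\leq \rho$ for some $c>0$, and $|D^{m}r|\leq C_{m}\rho^{1-m}$ for all $m\geq 1$. It is a scale function on $\{0<\rho<\delta_{0}\}$ if $\delta_{0}$ is small. For $x$ in this set, let $P_{x}$ be the Taylor polynomial of $g$ of degree $k$ at $x$. The derivatives $DP_{x}$ are uniformly bounded on the balls $B_{x}$.

If $a\in K$ is a nearest point to $x$, then $B_{x}\subset B(a,3\rho(x))$ and these balls have comparable radii. Write $f-P_{x}=w+(g-P_{x})$. The uniform convergence in \eqref{lebesgue} and Taylor's theorem show that $e(x,P_{x})\to 0$ as $\rho(x)\to 0$. Lemma \ref{defect} now gives a form $\theta$ with $(Rf)^{*}\sigma=\sigma+d\theta$ and
\begin{align}
|D^{m}(Rf-g)|&=o(\rho^{k-m})\qquad \mbox{for }0\leq m\leq k,\label{nearK}\\
|D^{m}\theta|&=o(\rho^{k-m})\qquad \mbox{for }0\leq m\leq k+1.\label{thetanearK}
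\end{align}
Extend $Rf$ by $g$ on $K$, and extend $\theta$ by zero. By Lemma \ref{zeroextension}, applied after multiplying by a cutoff function, both extensions are $C^{k}$ near $K$ and $D(Rf)=Dg$ on $K$.

Let $0\leq \chi\leq 1$ be smooth, equal to $1$ near $K$ and supported in $\{\rho<\delta\}$, with $|D\chi|\leq C/\delta$. Since $h=g$ near $K$, \eqref{nearK} shows that $\chi(Rf-h)\to 0$ in $C^{1}$ as $\delta\to 0$. Having fixed $\delta$, let $h'$ be the sum of $\id$ and a mollification of $h-\id$. Define
\[G=\chi Rf+(1-\chi)h'=h+\chi(Rf-h)+(1-\chi)(h'-h).\]
This map is $C^{k}$, satisfies (1) and is the identity outside a compact set. Choose first $\delta$ and then the mollification parameter so small that $|G^{*}\sigma-\sigma|\leq \tau$ everywhere. Then $DG$ is invertible everywhere. Being a proper local diffeomorphism of $\R^{n}$, the map $G$ is a diffeomorphism.

To construct $\Theta$, consider
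\[\xi=G^{*}\sigma-\sigma-d(\chi\theta).\]
This form vanishes near $K$ and outside a compact set, and it is smooth and closed on $U$. If $q=n$, its integral is zero, because $G$ is a compactly supported diffeomorphism and $\chi\theta$ is a compactly supported $C^{1}$ form. By the Poincar\'e lemma with compact supports, $\xi=d\zeta$ for a smooth compactly supported $(q-1)$-form $\zeta$ on $\R^{n}$.

The form $\zeta$ is closed near $K$. By Lemma \ref{globalize}(2), it is closed on a finite disjoint union of boxes $N\supset K$. Since $q-1\geq 1$, we can write $\zeta=d\zeta'$ on $N$ with $\zeta'$ smooth. Take $\chi'\in C^{\infty}_{c}(N)$ equal to $1$ near $K$, and put
\[\Theta=\chi\theta+\zeta-d(\chi'\zeta').\]
Then $d\Theta=G^{*}\sigma-\sigma$, which gives (2). Near $K$ we have $\Theta=\theta$, so (3) follows from \eqref{thetanearK}.
\end{proof}

Let $X_{t}$ be the vector fields associated to $\Theta$ in Lemma \ref{moser}. Proposition \ref{fill}(3) and Lemma \ref{moser}(1) give $|D^{m}X_{t}|=o(\rho^{k-m})$ for $0\leq m\leq k$, uniformly in $t$. By Lemma \ref{zeroextension}, the hypotheses of Lemma \ref{moser}(2) hold. Let $\psi$ be the resulting diffeomorphism and define $F=G\circ \psi$.

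Then $F$ is a compactly supported $C^{k}$ diffeomorphism. On $U$ we have $F^{*}\sigma=\psi^{*}(\sigma+d\Theta)=\sigma$. On $K$ we have $F=g=f$ and $DF=Dg$, so $F^{*}\sigma=\sigma$ there as well. Since $\mathcal{L}^{n}(\Omega\setminus K)<\varepsilon$, this proves Theorem \ref{lusin}.

\section{A Measure Preserving Map Without Approximation}

The proof of Theorem \ref{lusin} mollifies $f$ itself, and so uses the equation $f^{*}\sigma=\sigma$ off the set $K$. We now show that knowledge of the approximate derivative alone is not enough. Symplectic maps have unit Jacobian, so the example applies to both choices of $\sigma$.

\begin{theorem}\label{nolusin}
Let $0<\varepsilon<1$. There is a Borel map $f\colon [0,1]^{n}\to [0,1]^{n}$ such that:
\begin{enumerate}
\item $f$ preserves Lebesgue measure and is injective outside a null set.
\item At almost every point, $f$ is approximately differentiable and its approximate derivative is the identity.
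\item If $F\colon [0,1]^{n}\to \R^{n}$ is Lipschitz and $\det DF=1$ almost everywhere, then
\[\mathcal{L}^{n}(\{x\in [0,1]^{n}:F(x)=f(x)\})<\varepsilon.\]
\end{enumerate}
\end{theorem}

We use an open set of small measure whose density decays very slowly with the scale. Let $\ell_{m}=2^{-4^{m}}$ and
\[S=(0,1)\cap \bigcup_{m\geq 1}\bigcup_{i\in \mathbb{Z}}\big(i\ell_{m},\,(i+\varepsilon 2^{-m-1})\ell_{m}\big).\]
Then $\mathcal{L}^{1}(S)\leq \varepsilon/2$. Let $a_{j}$ be the infimum of $2^{j}\mathcal{L}^{1}(S\cap I)$ over intervals $I\subset (0,1)$ of length $2^{-j}$. If $j\leq 4^{m}$, then $2^{-j}$ is a multiple of $\ell_{m}$ and so $a_{j}\geq \varepsilon 2^{-m-1}$. Thus $\sum_{j=1}^{4^{m}}a_{j}\geq \varepsilon 2^{m-1}$ for every $m$, and
\begin{equation}\label{diverge}
\sum_{j\geq 1}a_{j}=\infty.
\end{equation}

Let $u(t)=\mathcal{L}^{1}([0,t]\setminus S)$ and define $T\colon [0,1]\to [0,1]$ by
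\[T(t)=\begin{cases} u(t) & \mbox{if }t\notin S,\\ u(1)+\mathcal{L}^{1}([0,t]\cap S) & \mbox{if }t\in S.\end{cases}\]
The map $T$ carries Lebesgue measure on $[0,1]\setminus S$ to Lebesgue measure on $[0,u(1)]$, and Lebesgue measure on $S$ to Lebesgue measure on $[u(1),1]$. It is injective on the union of $S$ and the set of density points of $[0,1]\setminus S$, and it has approximate derivative $1$ at each of these points. Put
\[f(x)=(T(x_{1}),x_{2},\ldots,x_{n}),\qquad g(x)=(u(x_{1}),x_{2},\ldots,x_{n}).\]
Then $f$ satisfies (1) and (2). The map $g$ is Lipschitz, it equals $f$ when $x_{1}\notin S$, and $\det Dg(x)=1-\mathbf{1}_{S}(x_{1})$ almost everywhere.

Fix $F$ as in (3) and let $E=\{x\in [0,1]^{n}:F(x)=g(x)\}$, which is compact. We will show that $E$ is null, so we may assume it is nonempty. Write $\rho(y)=\dist(y,E)$. Constants below may depend on the Lipschitz constant of $F$.

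\begin{proposition}\label{marcinkiewicz}
For every $x\in (0,1)^{n}$,
\[\int_{[0,1]^{n}}\frac{\rho(y)}{|x-y|^{n+1}}\dd y=\infty.\]
\end{proposition}

\begin{proof}
Since $F-g$ is Lipschitz and vanishes on $E$, we have $|F-g|\leq C\rho$. The $n$-form $(\det DF-\det Dg)\,dx_{1}\wedge \dots \wedge dx_{n}$ equals
\[\sum_{i=1}^{n}dF_{1}\wedge \dots \wedge dF_{i-1}\wedge d(F_{i}-g_{i})\wedge dg_{i+1}\wedge \dots \wedge dg_{n}.\]
Multiply by $\phi\in C^{\infty}_{c}((0,1)^{n})$ and integrate each term by parts, moving the derivative from $F_{i}-g_{i}$ to $\phi$. This gives
\begin{equation}\label{flux}
\int \phi(y)\mathbf{1}_{S}(y_{1})\dd y\leq C\int |D\phi|\,\rho.
\end{equation}

Choose $j_{0}$ so that the closure of $B(x,\sqrt{n}\,2^{-j_{0}})$ lies in $(0,1)^{n}$. For $j\geq j_{0}$ take $\phi\geq 0$, supported in $B(x,\sqrt{n}\,2^{-j})$ and equal to $1$ on the cube of side $2^{-j}$ centred at $x$, with $|D\phi|\leq C2^{j}$. Then \eqref{flux} yields
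\[a_{j}\leq C2^{j(n+1)}\int_{B(x,\sqrt{n}\,2^{-j})}\rho(y)\dd y.\]
For fixed $y\neq x$, the sum of $2^{j(n+1)}$ over those $j$ with $|x-y|<\sqrt{n}\,2^{-j}$ is at most $C|x-y|^{-n-1}$. Summing over $j\geq j_{0}$ and using \eqref{diverge} proves the claim.
\end{proof}

We finish with the classical computation of Marcinkiewicz \cite[Chapter I]{Ste70}. If $x\in E$, then $|x-y|\geq \rho(y)$. Tonelli's theorem therefore gives
\[\int_{E}\int_{[0,1]^{n}}\frac{\rho(y)}{|x-y|^{n+1}}\dd y\dd x\leq \int_{[0,1]^{n}\setminus E}\rho(y)\int_{|z|\geq \rho(y)}\frac{\dd z}{|z|^{n+1}}\dd y\leq C.\]
By Proposition \ref{marcinkiewicz}, this forces $\mathcal{L}^{n}(E)=0$. The set where $F=f$ is contained in $E\cup (S\times [0,1]^{n-1})$, so it has measure at most $\varepsilon/2$. This proves Theorem \ref{nolusin}.

\begin{thebibliography}{99}

\bibitem{AE79} S. Alpern and R. D. Edwards, \emph{Lusin's theorem for measure preserving homeomorphisms}, Mathematika 26 (1979), 33--43.

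\bibitem{Avi10} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010), 5--18.

\bibitem{BK98} D. Burago and B. Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. 8 (1998), 273--282.

\bibitem{CZ61} A. P. Calder\'on and A. Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. 20 (1961), 171--225.

\bibitem{CET94} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{CDS12} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{DM90} B. Dacorogna and J. Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 1--26.

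\bibitem{dR84} G. de Rham, \emph{Differentiable Manifolds}, Grundlehren Math. Wiss. 266, Springer, 1984.

\bibitem{EM70} D. G. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970), 102--163.

\bibitem{GGH25} P. Goldstein, Z. Grochulska and P. Haj{\l}asz, \emph{Constructing diffeomorphisms and homeomorphisms with prescribed derivative}, Adv. Math. 460 (2025).

\bibitem{Kat73} A. B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. 7 (1973), 535--571.

\bibitem{McM98} C. T. McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. 8 (1998), 304--314.

\bibitem{Mos65} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Spe16} G. Speight, \emph{Lusin approximation and horizontal curves in Carnot groups}, Rev. Mat. Iberoam. 32 (2016), 1423--1444.

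\bibitem{Ste70} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Tei20} P. Teixeira, \emph{On the conservative pasting lemma}, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1611.01694.

\bibitem{Whi51} H. Whitney, \emph{On totally differentiable and smooth functions}, Pacific J. Math. 1 (1951), 143--159.

\bibitem{Zeh77} E. Zehnder, \emph{Note on smoothing symplectic and volume preserving diffeomorphisms}, Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 828--854.

\bibitem{Zie89} W. P. Ziemer, \emph{Weakly Differentiable Functions}, Graduate Texts in Math. 120, Springer, 1989.

\end{thebibliography}

\end{document}
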